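# The Taylor tower of the moduli space of thickenings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a convergent tower for the moduli space of $n$-dimensional thickenings of a finite $k$-complex, for all $n\ge 6$, all $k\le n-3$ and every fundamental group. We identify all its layers integrally, in terms of a spectrum-level version of the cyclic Lie representations. This gives a complete obstruction theory for the existence, classification and compression of thickenings, with no metastable hypothesis. A relative version gives a convergent tower for Poincaré embeddings, answering a question of Klein. We also compute all orthogonal derivatives of $BG(V)$. Finally, for a thickening $W$ with finite fundamental group, we show that the spine and the rational Pontryagin classes determine $W\times D^2$ up to finitely many possibilities.

## 1. Introduction

### 1.1 The problem and earlier work

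Wall [Wa1] introduced thickenings in order to enumerate the compact $n$-manifolds with the simple homotopy type of a given complex $K$ of dimension $k\le n-3$. The homotopy type of the boundary is not prescribed. The best previous results I know are the following.

* **The stable range $n>2k$.** Thickenings are classified by $[K,BO]$ (Mazur [M], Wall [Wa1]).
* **The metastable range, roughly $2n\ge 3k+3$.** Wall found an EHP sequence for the suspension map $W\mapsto W\times I$, under a connectivity hypothesis on $K$. See also [AK, CW, Hab]. Aouina [A] defined a moduli space $\mathbf T_n(K)$ and removed the connectivity hypothesis. He gave a $(2n-3k-2)$-connected approximation to the fibres of the suspension map. Klein's recent compression theorem for Poincaré embeddings [K5] is also metastable.
* **Beyond the metastable range.** There are results for special complexes, such as wedges of spheres (through Haefliger's links [H1]) and two-cell complexes [C].

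The Goodwillie–Weiss tower [GW, GK2] describes smooth embeddings of a given manifold in codimension at least three. It does not apply to thickenings, where the manifold is the unknown, or to Poincaré embeddings. For the latter, Goodwillie and Klein [GK1] proved multiple disjunction estimates, and Klein asked whether there is a tower [K4, Question 1.2]. He constructed one for "unlinked" embeddings of a "sectioned" Poincaré space in a disc.

This paper treats both problems in the whole range of codimension at least three.

### 1.2 Definitions

Let $Q$ be a compact smooth $(n-1)$-manifold, possibly empty or with boundary, contained as a subcomplex in a finite connected complex $K$. Assume that, up to homotopy rel $Q$, the complex $K$ is obtained from $Q$ by attaching finitely many cells of dimension at most $k$, where $0\le k\le n-3$. Put $\pi=\pi_1K$.

A *thickening of $(K,Q)$* is a compact $n$-manifold $W$ with $\partial W=Q\cup_{\partial Q}\partial_1W$, together with a simple homotopy equivalence $K\to W$ rel $Q$. We require $\partial_1W\to W$ to be an isomorphism on $\pi_0$ and $\pi_1$. By duality, this map is then 2-connected.

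For $n\ge6$, let $\mathbf T_n(K,Q)$ be the realization of the Kan $\Delta$-set whose $q$-simplices are thickenings blocked over $\Delta^q$, as in [A, §3]. For $Q=\emptyset$ this is Aouina's space, and its set of components is Wall's set of thickenings. The stable tangent bundle gives a map to the space $\mathcal B$ of virtual vector bundles $\xi$ of rank $n$ on $K$ extending $TQ\oplus\mathbb R$.

There is also a *Poincaré version*. Here $(Q,\partial Q)$ is a finite Poincaré pair, and $\mathbf T_n(K,Q)$ is the space of factorizations $\partial Q\to B\to K$ such that $B\to K$ is 2-connected and $(K;Q,B)$ is an $n$-dimensional Poincaré triad. In this version $\mathcal B$ is defined with stable spherical fibrations, and $n\ge6$ is not needed.

**The coefficient spectra.** Let $\rho_j$ be the permutation representation of $\Sigma_j$, and let $\bar\rho_j=\rho_j/\mathbb R$. Let $\partial_j$ be the $j$-th Goodwillie derivative of the identity functor. Then
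$$\mathbf{Lie}(j)=S^{\bar\rho_j}\wedge\partial_j$$
is the $j$-th derivative of $\Omega\Sigma$. It is a wedge of $(j-1)!$ copies of $\mathbb S$. Iterated Samelson products identify its $\pi_0$ with the group $\mathrm{Lie}(j)$ of multilinear Lie words in $x_1,\dots,x_j$ [J, AM, Ko].

The $\mathbb Z\Sigma_{j-1}$-module $\mathrm{Lie}(j)$ is free of rank one. Hence
$$\mathbf{Lie}(j)|_{\Sigma_{j-1}}\simeq\Sigma^\infty_+\Sigma_{j-1},\tag{1}$$
which is coinduced from the trivial group. So for $j\ge2$ there is a unique homotopy class of $\Sigma_j$-maps
$$\beta_j:\operatorname{Ind}_{\Sigma_{j-1}}^{\Sigma_j}\mathbf{Lie}(j-1)\to\mathbf{Lie}(j)$$
inducing $u\mapsto[u,x_j]$ on $\pi_0$. Define
$$\mathbf C_j=\operatorname{fib}(\beta_j),\qquad \mathbb W_j=S^{2-2\bar\rho_j}\wedge\mathbf C_j .$$
Since $\beta_j$ is onto on $\pi_0$, the spectrum $\mathbf C_j$ is a wedge of $(j-2)!$ copies of $\mathbb S$. Its $\pi_0$ is the cyclic Lie, or Whitehouse, representation $\mathrm{Lie}((j))$. The spectrum $\mathbb W_2$ is $\mathbb S$ with trivial action.

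For $\xi\in\mathcal B$, put
$$\widetilde L_j(\xi)=\mathbb W_j\wedge\Gamma\big((K,Q)^j;\ \Delta_!S^{\xi\otimes\bar\rho_j}\big),\qquad L_j(\xi)=\widetilde L_j(\xi)_{h\Sigma_j}.$$
Here $S^{\xi\otimes\bar\rho_j}=S^{-\xi}\wedge(S^\xi)^{\wedge j}$. The fibre of $\Delta_!S^{\xi\otimes\bar\rho_j}$ at $(y_1,\dots,y_j)$ is the corresponding Thom spectrum over the space of points of $K$ equipped with a path to each $y_i$. The symbol $\Gamma$ denotes sections over $K^j$ that vanish where some coordinate lies in $Q$. The homotopy groups of $L_j(\xi)$ vanish below degree
$$\kappa_j=j(n-k-2)-n+4 .$$

### 1.3 Results

**Theorem A.** *In both the smooth and the Poincaré versions there is a tower*
$$\mathbf T_n(K,Q)\to\cdots\to\mathbf T_n^{(3)}\to\mathbf T_n^{(2)}\to\mathbf T_n^{(1)}=\mathcal B$$
*with the following properties.*

1. *The map $\mathbf T_n(K,Q)\to\mathbf T_n^{(j)}$ is $\kappa_{j+1}$-connected. In particular, the tower converges.*
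2. *Let $j\ge2$. A point $x\in\mathbf T_n^{(j-1)}$ over $\xi$ determines a point $o_j(x)\in\Omega^{\infty-1}L_j(\xi)$. The fibre of $\mathbf T_n^{(j)}\to\mathbf T_n^{(j-1)}$ over $x$ is the space of paths from $o_j(x)$ to $0$. Thus $x$ lifts exactly when $o_j(x)$ vanishes in $\pi_{-1}L_j(\xi)$, and the fibre is then $\Omega^\infty L_j(\xi)$.*
3. *Product with $I$ extends to a map of towers. It is an equivalence on $\mathcal B$. On the fibres in (2), it is induced by $S^0\to S^{\bar\rho_j}$.*

The classification therefore ends at any stage $j$ with $(j+1)(n-k-2)\ge n-3$. If $o_j(x)=0$, the components of $\mathbf T_n^{(j)}$ over that of $x$ are the orbits of $\pi_1(\mathbf T_n^{(j-1)},x)$ on a torsor for $\pi_0L_j(\xi)$. The theorem identifies the groups. Evaluating the obstructions and these actions for a particular $K$ is a further calculation.

The lowest homotopy group of a layer is
$$\pi_{\kappa_j}L_j(\xi)=\Big(\mathrm{Lie}((j))\otimes \mathrm{sgn}^{\,n-k}\otimes w_1(\xi)^{\,j-1}\otimes H^k(K,Q;\mathbb Z\pi)^{\otimes j}\Big)_{\pi\times\Sigma_j},$$
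as one reads off from (3) below. For $j=2$ and a wedge of $k$-spheres with $n=2k$, this is the group of $(-1)^k$-quadratic forms. For $j=3$ and $K$ a point, it is $\mathbb Z$ for odd $n$ and $\mathbb Z/2$ for even $n$. This agrees with Haefliger's first group of knotted spheres in codimension $n$ [H2].

**Corollary B (compression).** *Let $\alpha\in\mathbf T_{n+1}(K)$ have stable tangent bundle $\xi\oplus\mathbb R$. Let $\mathbf F$ be the fibre over $\alpha$ of the suspension map $\mathbf T_n(K)\to\mathbf T_{n+1}(K)$. There is a tower with $\mathbf F^{(1)}=*$ and $\kappa_{j+1}$-connected maps $\mathbf F\to\mathbf F^{(j)}$. Its fibres are as in Theorem A(2), with $L_j(\xi)$ replaced by*
$$\big(S(\bar\rho_j)_+\wedge\widetilde L_j(\xi)\big)_{h\Sigma_j}.$$

For $j=2$ this spectrum is $\Gamma(K\times K;S^\xi_x\wedge(\Omega_x^yK)_+)$, and $\kappa_3=2n-3k-2$. So Aouina's approximation is recovered at the first nontrivial stage.

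**Theorem C (embeddings).** *Let $P$ and $N$ be finite $d$-dimensional Poincaré pairs, with $N$ connected. Suppose that $P$ is equivalent to a finite complex of dimension $p\le d-3$ and that $\partial P\to P$ is 2-connected. Let $\mathrm{Emb}_f$ be the fibre over $f\in\operatorname{Map}(P,N)$ of the space of Poincaré embeddings of $P$ in $N$.*

*There is a tower under $\mathrm{Emb}_f$ whose first stage is the space of stable equivalences $TP\simeq f^*TN$. The map to its $j$-th stage is $\big((j+1)(d-p-2)-d+3\big)$-connected. Its fibres are as in Theorem A(2), with spectra*
$$\Sigma^{-1}\Big(\mathbb W_j\wedge\Gamma\big(P^j;(f^j)^*\Delta_!S^{TN\otimes\bar\rho_j}\big)\Big)_{h\Sigma_j}.$$
*The same holds for block embeddings of compact smooth manifolds with $d\ge5$, using stable vector bundle isomorphisms in the first stage.*

These connectivities are the same as those of the Goodwillie–Weiss tower. Theorem C answers Klein's question with an arbitrary target and with no sectioning or unlinking hypothesis.

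**Corollary D.** *Let $G(V)$ be the monoid of self-equivalences of the sphere $S(V)$. For $m\ge1$, the $m$-th orthogonal derivative of $V\mapsto BG(V)$ is $O(m)_+\wedge_{h\Sigma_{m+1}}\mathbb W_{m+1}$, where $\Sigma_{m+1}$ maps to $O(m)$ by $\bar\rho_{m+1}$.*

**Theorem E (finiteness).** *Suppose that $\pi_1K$ is finite, $\dim K\le n-3$ and $n\ge6$. As $W$ ranges over the $n$-thickenings of $K$ with given rational Pontryagin classes, the thickenings $W\times D^2$ fall into finitely many equivalence classes. In general this fails for $W\times D^1$.*

### 1.4 Method

Surgery identifies a thickening with a fibrewise desuspension of a twisted dualizing spectrum (§3). The link between dualizing spectra, desuspensions and embeddings is due to Klein [K2, K3], and the dualizing spectrum also appears in [A].

We apply Weiss's orthogonal calculus to the space of these desuspensions. Applying calculus to whole categories is an idea of Heuts [He]. Our desuspensions are unpointed, and the space of them may be empty, so convergence includes an existence theorem (§4). Forgetting basepoints is also what produces the bracket $\beta_j$ in the layers (§5).

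## 2. Tools

We work in $\infty$-categories, so all limits, colimits and fibres are homotopy invariant. Group actions on spectra are Borel actions. A space is *$c$-connective* if it is $(c-1)$-connected. For $c=0$ this means nonempty, and for $c<0$ it is no condition. A map of spaces or spectra is *$c$-connected* if its fibres are $c$-connective.

### 2.1 Duality

Let $\mathrm{Sp}^K$ be the category of spectra parametrized over $K$. Write $\int_K$ for the colimit and $\iota:Q\to K$ for the inclusion. An *$a$-cell* is an object $\Sigma^ax_!\mathbb S$ with $x\in K$.

Let $C_*(E)$ be the $\mathbb Z\pi$-chain complex of $\int_{\widetilde K}E$, where $\widetilde K$ is the universal cover. By the Hurewicz theorem, a bounded below $E$ is fibrewise $c$-connective if and only if $C_*(E)$ is $c$-connective.

The assignment $D\mapsto\int_K(D\wedge-)$ identifies $\mathrm{Sp}^K$ with the category of colimit-preserving functors $\mathrm{Sp}^K\to\mathrm{Sp}$. Since $K$ and $Q$ are finite, there are therefore *dualizing spectra* $D$ and $D_K$ with
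$$\Gamma(K,Q;E)=\int_KD\wedge E,\qquad \Gamma(K;E)=\int_KD_K\wedge E .$$
They fit in a fibre sequence $D\to D_K\to\iota_!D_Q$. The object $D$ has one $(-a)$-cell for each $a$-cell of $(K,Q)$. The Yoneda lemma gives
$$\operatorname{map}_K(D_K,E)\simeq\int_KE.\tag{2}$$
Here a class on the right corresponds to the natural transformation given by cap product with it.

Applying duality in each coordinate of $K^j$, followed by the projection formula, gives
$$\widetilde L_j(\xi)\simeq\int_K S^{4-\xi}\wedge\mathbf C_j\wedge(S^{\xi-2}\wedge D)^{\wedge j}.\tag{3}$$

### 2.2 Unpointed stabilization

For an unpointed space $F$, put
$$\sigma F=\operatorname{cofib}(\Sigma^\infty_+F\to\mathbb S).$$
This functor takes joins to smash products, and $\sigma S(V)=S^V$. If $F$ is pointed, then $\sigma F\simeq\Sigma^\infty\Sigma F$ and $F*S(V)\simeq S^V\wedge F$. For a space $B$ over $K$, write $\sigma_KB\in\mathrm{Sp}^K$ for the fibrewise construction.

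For $e:\mathbb S\to E$, let $\operatorname{Null}(e)$ be its space of nullhomotopies. The functor $\sigma$ from spaces to spectra under $\mathbb S$ is left adjoint to $\operatorname{Null}$. By Freudenthal's theorem, the unit is $(2c-1)$-connected on $c$-connective spaces, for $c\ge1$.

### 2.3 Goodwillie calculus

We use the following facts from [G].

**(G1)** A simply connected unpointed space $F$ is the limit of a natural tower $P_iF$ with $P_0F=*$. There are natural fibre sequences
$$P_iF\to P_{i-1}F\to\Omega^{\infty-1}\big(\partial_i\wedge(\Sigma^{-1}\sigma F)^{\wedge i}\big)_{h\Sigma_i}.$$
In this unpointed form, the delooping is [L, Theorem 6.1.2.4]. The last term is determined by its restriction to pointed spaces [G, Theorem 4.1].

**(G2)** A natural transformation that is $((i+1)c-b)$-connected on $c$-connective spaces, for a constant $b$ and all large $c$, is a $P_i$-equivalence. Finitary $i$-homogeneous functors of pointed spaces form a category equivalent to spectra with $\Sigma_i$-action.

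### 2.4 Orthogonal calculus

Let $\mathcal J$ be the category of finite-dimensional inner product spaces and linear isometric embeddings. For a functor $\Phi$ from $\mathcal J$ to spaces or spectra, put
$$\tau_m\Phi(V)=\lim_{0\ne U\subset\mathbb R^{m+1}}\Phi(V\oplus U),\qquad T_m\Phi=\operatorname*{colim}_a\tau_m^a\Phi .$$
The limit is over the topological poset of nonzero subspaces. We use these results of Weiss.

**(W1)** $T_m\Phi$ is the universal polynomial approximation of degree at most $m$. The functor $T_m$ preserves finite limits and commutes with shifts $\Phi\mapsto\Phi(V_0\oplus-)$. The functor $T_0\Phi$ is constant with value $\operatorname{colim}_a\Phi(\mathbb R^a)$ [We1, §§5–6; We2].

**(W2)** If $\Phi\to\Phi'$ is $((m+1)\dim V-b)$-connected at every $V$, then its image under $\tau_m$ is $((m+1)\dim V-b+1)$-connected at every $V$. In particular, it is a $T_m$-equivalence [We2, Lemma e.3].

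**(W3)** For $m\ge1$, the formula $V\mapsto(S^{\mathbb R^m\otimes V}\wedge\Theta)_{hO(m)}$ gives an equivalence from spectra $\Theta$ with $O(m)$-action to $m$-homogeneous spectrum-valued functors. Applying $\Omega^\infty$ gives a further equivalence to $m$-homogeneous pointed space-valued functors [We1, Theorem 7.3; BO].

**(W4)** Let a finite group $\Sigma$ act on a spectrum $E$ and on an inner product space $\lambda$. The fibre of
$$E_{h\Sigma}\to\lim_{0\ne U\subset\mathbb R^{m+1}}(S^{U\otimes\lambda}\wedge E)_{h\Sigma}$$
is $(\mathcal J(\mathbb R^{m+1},\lambda)_+\wedge E)_{h\Sigma}$. It vanishes if $\dim\lambda\le m$ [We1, Proposition 5.3 and Example 5.7].

We need a version of (W3) for functors that may take empty values.

**Lemma 2.1.** *Let $m\ge1$. Let $H$ be a space-valued polynomial functor of degree at most $m$, with $H(V)$ being $(m\dim V-b)$-connective for a constant $b$. Then there are an $m$-homogeneous spectrum-valued functor $\Lambda$ and a map $e:\mathbb S\to\Lambda(0)$ such that, naturally in $V$,*
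$$H(V)\simeq\operatorname{Null}(\mathbb S\to\Lambda(V)).$$
*Any other such pair $(\Lambda',e')$ with bounded below coefficient spectrum is equivalent to $(\Lambda,e)$.*

*Proof.* Put $\Lambda=T_m\sigma H$, with its canonical map from $\mathbb S$. By (W2), $T_{m-1}\sigma H=0$, so $\Lambda$ is homogeneous. The unit $H\to\operatorname{Null}(\mathbb S\to\sigma H)$ is $(2m\dim V-b')$-connected for some $b'$. Since $2m\ge m+1$, it is a $T_m$-equivalence. Applying $T_m$ proves existence.

Given $(\Lambda',e')$, the counit $\sigma H\to\Lambda'$ is a map under $\mathbb S$. For large $V$ it is the suspension of the counit $\Sigma^\infty\Omega^\infty\to\mathrm{id}$ at $\Sigma^{-1}\Lambda'(V)$. So it is $(2m\dim V-b'')$-connected for some $b''$, and hence a $T_m$-equivalence. ∎

## 3. Thickenings are desuspensions

Put $Y_0=\iota_!\sigma_Q(\partial Q)$. For $\xi\in\mathcal B$, put $Y=S^\xi\wedge D$. Duality for $Q$ gives $\Sigma Y_0\simeq S^\xi\wedge\iota_!D_Q$, so there is a cofibre sequence
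$$Y_0\to Y\to S^\xi\wedge D_K.\tag{4}$$
The object $Y$ has finitely many cells, of dimensions between $n-k$ and $n$.

Let $\mathcal M_\xi$ be the space of factorizations $\partial Q\to B\to K$ with $B\to K$ 2-connected, equipped with an equivalence $\sigma_KB\simeq Y$ under $Y_0$.

**Proposition 3.1.** *The space $\mathbf T_n(K,Q)$ is equivalent to the space over $\mathcal B$ with fibres $\mathcal M_\xi$. Product with $I$ corresponds to fibrewise join with $S^0$.*

*Proof.* Given a factorization $B$, put $\partial=Q\cup_{\partial Q}B$. There is a cofibre sequence $Y_0\to\sigma_KB\to\sigma_K\partial$. By (4), a map $Y\to\sigma_KB$ under $Y_0$ is the same as a map $S^\xi\wedge D_K\to\sigma_K\partial$ over $\Sigma Y_0$. By (2), this is the same as a map
$$c:\mathbb S\to\int_KS^{-\xi}\wedge\sigma_K\partial=(K/\partial)^{-\xi}$$
whose boundary is identified with the collapse map $\mathbb S\to(Q/\partial Q)^{-TQ}$.

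The map $Y\to\sigma_KB$ is an equivalence exactly when cap product with $c$ gives Poincaré duality for $(K,\partial)$. In that case the five lemma gives duality for $(B,\partial Q)$ with coefficients pulled back from $K$. These are all coefficient systems, since $\pi_1B=\pi$. Also $C_*(\widetilde B)$ is equivalent to a finite free complex, so $B$ is homotopy finite [Wa3].

The total space $\mathcal N$ of the family $\mathcal M_\xi$ is therefore the space of Poincaré thickenings with normal data $(\xi,c)$ extending those of $Q$. In the Poincaré version these data form a contractible space, by uniqueness of the Spivak fibration [K2]. This proves that version.

In the smooth version, the tangent bundle and the Pontryagin–Thom collapse give a map $\mathbf T_n(K,Q)\to\mathcal N$. As usual in surgery theory [Qn], we model $\mathcal N$ by data blocked over simplices. We also add to each manifold simplex the contractible choices needed to define its collapse map.

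Consider a $q$-simplex of $\mathcal N$, with $q\ge0$, whose boundary is lifted to $\mathbf T_n(K,Q)$. It determines a finite Poincaré triad $(X;X_0,X_1)$ of dimension $n+q\ge6$, with $X\simeq K$ and $X_1\simeq B$. The part $X_0$ is a manifold, namely the union of $Q\times\Delta^q$ and the given faces.

By transversality, $(\xi,c)$ gives a degree one normal map to this triad which is the identity over $X_0$. Since $\pi_1X_1\cong\pi_1X$, the $\pi$–$\pi$ theorem [Wa2, Theorem 3.3 and §17D] makes it normally bordant rel $X_0$ to a homotopy equivalence of triads $W\to X$.

Every element of $\mathrm{Wh}(\pi)$ is realized by an $h$-cobordism on $\partial_1W$ rel boundary. Attaching a suitable one makes $K\times\Delta^q\to W$ simple and preserves the normal bordism class. Thus the simplex lifts up to homotopy rel boundary, and the map is an equivalence.

Finally, $\partial_1(W\times I)=\partial_1W\times I\cup W\times\partial I$ is the fibrewise join with $S^0$, and the collapse map of a product is the product of the collapse maps. ∎

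**Functoriality in $V$.** Let $F_Q$ be the family of fibres of $\partial Q\to Q$. Let $\mathcal C(V)$ be the category of families of spaces $B$ over $K$ with a map $F_Q*S(V)\to\iota^*B$. Equivalently, it is the category of factorizations $\partial(Q\times D(V))\to B\to K$.

Fibrewise join with $S(U)$ defines $\mathcal C(V)\to\mathcal C(V\oplus U)$ and makes $\mathcal C$ a functor on $\mathcal J$. Let $\mathcal E$ be the category of objects of $\mathrm{Sp}^K$ under $Y_0$. Since $\sigma$ takes joins to smash products, $B\mapsto S^{-V}\wedge\sigma_KB$ is a map from $\mathcal C$ to the constant functor $\mathcal E$.

Fix $\xi$. Let $\mathcal M(V)$ be the space of objects $B\in\mathcal C(V)$ with simply connected fibres, equipped with an equivalence $S^{-V}\wedge\sigma_KB\simeq Y$ in $\mathcal E$. Then $\mathcal M(0)=\mathcal M_\xi$. The shifted functor $\mathcal M(V_0\oplus-)$ is the same construction for $Q\times D(V_0)$ and $\xi\oplus V_0$.

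A map of simply connected spaces which is a stable equivalence is an equivalence. Hence the space of paths from $B$ to $B'$ in $\mathcal M(V)$ is the fibre over the identity of
$$\operatorname{Map}_{\mathcal C(V)}(B,B')\to\operatorname{Map}_{\mathcal E}(Y,Y).\tag{5}$$

## 4. Convergence

Put $r=n-k-2\ge1$ and fix $j\ge2$. In this section $U$ ranges over the nonzero subspaces of $\mathbb R^{j-1}$.

### 4.1 Over a point

Let $\mathcal S'$ be the limit over $U$ of the category of spaces, along the join functors. An object $Z$ is a family of spaces $Z_U$ with coherent equivalences
$$Z_U*S(U'\ominus U)\simeq Z_{U'}\qquad(U\subset U').$$
The spectrum $\sigma Z=S^{-U}\wedge\sigma Z_U$ is independent of $U$, because the indexing category has a terminal object. Call $Z$ *good* if every $Z_U$ is simply connected and $\sigma Z$ is $(r+2)$-connective.

A space $A$ gives an object $\ell A=(A*S(U))_U$. Put
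$$\Xi(Z)=\operatorname{Map}(\ell\emptyset,Z)=\lim_U\operatorname{Map}(S(U),Z_U).$$
For $s\in\Xi(Z)$, let $R_sZ$ be the fibre over $s$ of $\operatorname{Map}(\ell *,Z)\to\Xi(Z)$. The functor $A\mapsto A*S(U)$ preserves colimits as a functor to spaces under $S(U)$. So $R$ is right adjoint to $\ell$, regarded as a functor to objects under $\ell\emptyset$.

**Lemma 4.1.** *Let $Z$ be good and let $A$ be $(r+1)$-connective.*

(a) *$\Xi(Z)$ is $((j-1)r+1)$-connective.*

(b) *The unit $A\to R\ell A$ is $jr$-connected.*

(c) *For every $s$, the space $R_sZ$ is $(r+1)$-connective, and the counit induces a $(jr+2)$-connected map $\sigma R_sZ\to\sigma Z$.*

*Proof.* Put $X=\Sigma^{-1}\sigma Z$. The spectrum $E_i=\partial_i\wedge X^{\wedge i}$ is $(ir+1)$-connective. For a representation $\lambda$ of $\Sigma_i$, put
$$H_i(\lambda)=\lim_U(S^{U\otimes\lambda}\wedge E_i)_{h\Sigma_i}.$$
By (W4), this is $(ir+1)$-connective, and it equals $(E_i)_{h\Sigma_i}$ when $\dim\lambda\le j-2$.

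Apply (G1) to each $Z_U$. This expresses $\operatorname{Map}(\ell *,Z)=\lim_UZ_U$ as the limit of a tower of principal fibrations classified by maps to the connected spaces $\Omega^{\infty-1}H_i(\rho_i)$. So it is nonempty. Choose a point in it, with image $s_0\in\Xi(Z)$.

The $Z_U$ are now pointed, with structure maps $Z_U\wedge S^{U'\ominus U}\to Z_{U'}$. The fibre sequence defining $R_{s_0}Z$ is
$$\lim_U\Omega^UZ_U\to\lim_UZ_U\to\lim_U\operatorname{Map}(S(U),Z_U).$$
This sequence is defined for any system of pointed spaces with such structure maps, whether or not they are equivalences. We may therefore form it for the systems $P_iZ_U$ and their delooped layers, using assembly maps.

On the $i$-th layer, assembly is given by the diagonal of $S^{U'\ominus U}$. So the three terms are limits of towers of principal fibrations, whose layers are $\Omega^\infty$ of the terms of the cofibre sequence
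$$H_i(\bar\rho_i)\to H_i(\rho_i)\to H_i(\rho_i)/H_i(\bar\rho_i).$$
The first map is induced by $\bar\rho_i\subset\rho_i$. The last term vanishes for $i\le j-2$ and is always $(ir+1)$-connective. This proves (a).

For (b), choose a basepoint in $A$ and take $Z=\ell A$. On layers, the unit is $(E_i)_{h\Sigma_i}\to H_i(\bar\rho_i)$. This is an equivalence for $i\le j-1$. The remaining layers on both sides are $(jr+1)$-connective, which proves (b).

For (c), we may assume $s=s_0$, by (a). The tower shows that $A'=R_{s_0}Z$ is $(r+1)$-connective. Let $\epsilon:\ell A'\to Z$ be the counit, which is a pointed map. The map $R\epsilon$ is left inverse to the $jr$-connected unit of $A'$. Hence its fibre is $(jr+1)$-connective.

Let $F$ be the fibre of $\Sigma^\infty A'\to X$. Suppose its lowest nonzero homotopy group is in degree $q$. The map induced by $\epsilon$ on $E_i$ has $(q+(i-1)r)$-connective fibre. By (W4), so does the map on $H_i(\bar\rho_i)$. For $i=1$ that fibre is $F$. Since $r\ge1$, it follows that
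$$\pi_q\operatorname{fib}(R\epsilon)\to\pi_qF$$
is onto. Therefore $q\ge jr+1$. Suspending once gives (c). ∎

### 4.2 Over $K$

The next lemma is a variant of Klein's truncation lemma [K1].

**Lemma 4.2.** *Let $A\in\mathcal C(0)$ have simply connected fibres, and let $\sigma_KA\to Y$ be an $(n+2)$-connected map in $\mathcal E$. Then there is a map $B\to A$ in $\mathcal C(0)$ such that $B$ has simply connected fibres, $\dim(B,\partial Q)\le n+1$, and $\sigma_KB\to Y$ is an equivalence.*

*Proof.* All chains have coefficients in $\mathbb Z\pi$. Let $G$ be the fibre of $\sigma_K(\partial Q)\to\sigma_KA\to Y$. Counting cells shows that $C_*(G)$ is equivalent to a finite free complex in degrees $0,\dots,n-1$.

Every $B\to A$ gives a chain map $C_*(B,\partial Q)\to C_*(G)$. This is an equivalence exactly when $\sigma_KB\to Y$ is. For $B=A$ it is $(n+1)$-connected, so $H_n(A,\partial Q)=0$.

Let $A'$ be the relative $n$-skeleton of $(A,\partial Q)$. The cone of $C_*(A',\partial Q)\to C_*(G)$ is a free complex in degrees $0,\dots,n+1$. Its only homology is in the top degree, and equals $M=H_n(A',\partial Q)$. So $M$ is projective. By the Eilenberg swindle, we can make $M$ free by wedging $n$-spheres onto $A'$ and mapping them trivially to $A$.

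The map $A'\to A$ is $n$-connected, and $n\ge3$. By the relative Hurewicz theorem and the vanishing of $H_n(A,\partial Q)$, the map
$$\pi_{n+1}(A,A')\cong H_{n+1}(A,A')\to M$$
is onto. Attach $(n+1)$-cells to $A'$ along lifts of a basis of $M$. The result is the required $B$. ∎

In particular, every $B\in\mathcal M(0)$ has dimension at most $n+1$ relative to $\partial Q$, up to equivalence.

**Proposition 4.3.** *The map $\mathcal M(V)\to T_{j-2}\mathcal M(V)$ is $\big((j-1)\dim V+jr-n\big)$-connected.*

*Proof.* By (W2), it suffices to prove this for $\tau_{j-2}$ in place of $T_{j-2}$. Shifting by $V$ increases both $n$ and $r$ by $\dim V$, so we may assume $V=0$. We may also assume $jr\ge n$, since otherwise there is nothing to prove.

Let $\mathcal C'=\lim_U\mathcal C(U)$. An object is a family $Z:K\to\mathcal S'$ with a map $\ell F_Q\to\iota^*Z$. A point of $\tau_{j-2}\mathcal M(0)$ is a fibrewise good $Z\in\mathcal C'$ with an equivalence $\sigma Z\simeq Y$ in $\mathcal E$.

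The composite $\ell\emptyset\to\ell F_Q\to\iota^*Z$ is a section of $\Xi(Z)$ over $Q$. Let $\Gamma_Z$ be the space of its extensions over $K$. By Lemma 4.1(a), $\Gamma_Z$ is $c$-connective for
$$c=(j-1)r+1-k=jr-n+3.$$
For $s\in\Gamma_Z$, the fibrewise adjunction makes $R_sZ$ an object of $\mathcal C(0)$. For every $B\in\mathcal C(0)$ it gives a fibre sequence, with fibre taken over $s$,
$$\operatorname{Map}_{\mathcal C(0)}(B,R_sZ)\to\operatorname{Map}_{\mathcal C'}(\ell B,Z)\to\Gamma_Z.\tag{6}$$

*Surjectivity on components.* Choose $s\in\Gamma_Z$. By Lemma 4.1(c), the object $R_sZ$ satisfies the hypotheses of Lemma 4.2. We obtain $B\to R_sZ$ with $B\in\mathcal M(0)$. Its adjoint $\ell B\to Z$ is a stable equivalence between families of simply connected spaces, so it is an equivalence.

*Path spaces.* Let $B,B'\in\mathcal M(0)$, and consider
$$\operatorname{Map}_{\mathcal C(0)}(B,B')\to\operatorname{Map}_{\mathcal C(0)}(B,R\ell B')\to\operatorname{Map}_{\mathcal C'}(\ell B,\ell B').$$
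The first map is $(jr-n-1)$-connected, by Lemma 4.1(b) and the dimension bound on $B$. The second is $(jr-n+2)$-connected, by (6). Take fibres over the identity of $Y$, as in (5). We find that $\mathcal M(0)\to\tau_{j-2}\mathcal M(0)$ is $(jr-n-1)$-connected on all path spaces. Since it is also onto on components, it is $(jr-n)$-connected. ∎

## 5. The layers

For pointed families, $\iota_!$ denotes the pointed pushforward.

**Lemma 5.1.** *For large $V_0$, there is a point of $\mathcal M(V_0)$ of the form $B=\Sigma A$ with the following properties. We have $F_Q*S(V_0)=\Sigma A_0$. The structure map of $B$ comes from suspending a pointed map $\iota_!A_0\to A$. The family $A$ has simply connected fibres and is obtained from $\iota_!A_0$ by attaching finitely many cells.*

*Moreover, $T_0\mathcal M\simeq *$.*

*Proof.* A unit vector in $V_1$ makes $A_0=F_Q*S(V_1)$ pointed, with $\Sigma^\infty\iota_!A_0=S^{V_1-1}\wedge Y_0$. By (4), $S^{V_1-1}\wedge Y$ is obtained from this spectrum by attaching finitely many cells. Each stable attaching map is realized by a map of spaces after enlarging $V_1$. This constructs $A$, and further suspension makes its fibres simply connected. Take $V_0=V_1\oplus\mathbb R$.

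Let $B'$ be any other point, at any level, and use subscripts $V$ for stabilizations. Evaluate maps $B_V\to B'_V$ on the base section. The target of this evaluation is a space of sections of $B'_V$ rel $Q$, whose connectivity tends to infinity with $\dim V$. The fibres are spaces of pointed maps under the suspension of $\iota_!A_0$. Since $A$ is finite relative to $\iota_!A_0$, their colimit is $\operatorname{Map}_{\mathcal E}(Y,Y)$.

So (5) becomes an equivalence in the colimit. The space of paths from $B$ to $B'$ in $T_0\mathcal M$ is therefore contractible. ∎

**Proposition 5.2.** *Point $\mathcal M(V_0\oplus-)$ by this $B$. For $j\ge2$, its homogeneous layer of degree $j-1$ is*
$$V\mapsto\Omega^\infty L_j(\xi\oplus V_0\oplus V).$$

*Proof.* Shift notation so that $V_0=0$. Put
$$J=\Omega\Sigma,\qquad A_V=S^V\wedge A,\qquad B_V=\Sigma A_V,\qquad \bar A=A/\iota_!A_0.$$
By (4),
$$\Sigma^\infty A=S^{\xi-2}\wedge D,\qquad\Sigma^\infty\bar A=S^{\xi-2}\wedge D_K.\tag{7}$$
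Let $S_{K/Q}$ be the pointed family $\operatorname{cofib}(\iota_!S^0\to S^0)$. Pointed maps out of it are sections over $K$ that are trivial over $Q$. There is a canonical map
$$\mathrm{diag}:\bar A\to A/\iota_!\iota^*A=S_{K/Q}\wedge A.$$

**Step 1: reduction to a commutator.** Let $\operatorname{End}(V)=\operatorname{Map}_{\mathcal C(V)}(B_V,B_V)$, pointed by the identity. The target of (5) is constant in $V$. So $\Omega^2\mathcal M$ and $\Omega\operatorname{End}$ have the same layers in positive degrees.

Evaluation on the base section gives a fibre sequence
$$\operatorname{End}_*(V)\to\operatorname{End}(V)\to\operatorname{Map}_{K,*}(S_{K/Q},B_V).$$
The fibre consists of pointed maps $A\to\Omega^VJA_V$ that agree on $\iota_!A_0$ with the unit $\eta$. Multiplying by $\eta^{-1}$ in the loop coordinate of $J$ identifies it with $\operatorname{Map}_{K,*}(\bar A,\Omega^VJA_V)$. This is natural in $V$, because the stabilization maps of $\Omega^VJA_V$ are loop maps. Hence $\Omega\operatorname{End}$ is the fibre of the connecting map
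$$\delta:\operatorname{Map}_{K,*}(S_{K/Q},JA_V)\to\operatorname{Map}_{K,*}(\bar A,\Omega^VJA_V).$$

To describe $\delta$, let $X'$ and $X$ be arbitrary pointed spaces, and put $X_V=S^V\wedge X$. The monodromy of the evaluation fibration
$$\operatorname{Map}\big((\Sigma X')*S(V),(\Sigma X)*S(V)\big)\to(\Sigma X)*S(V)$$
is an action of $JX_V$ on $\operatorname{Map}_*(X',\Omega^VJX_V)$. It is natural in $X'$, $X$ and $V$. By the Yoneda lemma, it comes from an action of $JX_V$ on the pointed space $\Omega^VJX_V$, natural in $X$ and $V$. For each fixed $V$, this is the usual action by pointwise conjugation of loops. Define
$$w_V:JX_V\wedge X\to\Omega^VJX_V,\qquad w_V(\gamma,x)=(\gamma\cdot\eta(x))\,\eta(x)^{-1}.$$
Then, naturally in $V$,
$$\delta(\gamma)=w_V\circ(\gamma\wedge1)\circ\mathrm{diag}.$$

**Step 2: differentiating the commutator.** Put
$$\mathbb D_iX=(\mathbf{Lie}(i)\wedge X^{\wedge i})_{h\Sigma_i},\qquad J_i=\operatorname{fib}(J\to P_{i-1}J).$$
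If $X$ is $c$-connective with $c\ge1$, then $J_iX$ is $ic$-connective and $J_iX\to\Omega^\infty\mathbb D_iX$ is $(i+1)c$-connected. By (G2) and Freudenthal's theorem, the functor $X\mapsto J_{j-1}X_V\wedge X$ has trivial $P_{j-1}$, and its $P_j$ is $\Omega^\infty(\mathbb D_{j-1}X_V\wedge X)$.

Thus $w_V$ induces a square, natural in $X$ and $V$:
$$\begin{array}{ccc}
J_{j-1}X_V\wedge X&\longrightarrow&\Omega^VJ_jX_V\\
\downarrow&&\downarrow\\
\Omega^\infty(\mathbb D_{j-1}X_V\wedge X)&\longrightarrow&\Omega^\infty(S^{-V}\wedge\mathbb D_jX_V).
\end{array}\tag{8}$$
Identify $\rho_{j-1}$ with $\bar\rho_j|_{\Sigma_{j-1}}$ by the composite $\rho_{j-1}\subset\rho_j\to\bar\rho_j$. By (G2), the bottom map of (8) is induced by a $\Sigma_j$-map, natural in $V$,
$$b_V:\operatorname{Ind}\mathbf{Lie}(j-1)\wedge S^{V\otimes\bar\rho_j}\to\mathbf{Lie}(j)\wedge S^{V\otimes\bar\rho_j}.$$

We claim that $b\simeq\beta_j\wedge1$ as equivariant natural transformations.

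First, they agree on homology for each $V$. For $V=0$, the commutator induces the Samelson product, so $b_0$ induces $u\mapsto[u,x_j]$. For general $V$, the map $w_V$ is adjoint to $w_0$ evaluated on $X_V$. So $S^V\wedge b_V$ is obtained from $b_0\wedge S^{V\otimes\rho_j}$ by regarding $S^V$ as the last coordinate in the source and as the diagonal in the target. These two splittings of $\rho_j$ differ by a shear, which has determinant one.

Second, such natural transformations are determined by their effect on homology. Put $m=j-1$. By adjunction and (1), their homotopy classes correspond to nonequivariant natural transformations
$$\mathbf{Lie}(m)\wedge S^{\mathbb R^m\otimes V}\to\Sigma^\infty S^{\mathbb R^m\otimes V}.$$
The source is a finite wedge of copies of the target. By (W3), the homotopy classes of endomorphisms of the target form the group
$$\pi_0\Sigma^\infty_+O(m)=\mathbb Z\{1,t\},$$
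where $t$ is a reflection. The element $a+a't$ acts on homology by $a+(-1)^{\dim V}a'$. It is therefore determined by its effect for $\dim V=0$ and $1$. This proves the claim.

**Step 3: duality.** The families $S_{K/Q}$ and $\bar A$ are finite. So the functors
$$V\mapsto\operatorname{map}_K(S_{K/Q},\mathbb D_iA_V),\qquad V\mapsto\operatorname{map}_K(\bar A,S^{-V}\wedge\mathbb D_iA_V)$$
are homogeneous of degrees $i$ and $i-1$. By (W2), the Goodwillie tower of $J$ induces the Weiss towers of the source and target of $\delta$. By (8), the map induced by $\delta$ on layers of degree $j-1$ is $\Omega^\infty$ of the composite
$$\operatorname{map}_K(S_{K/Q},\mathbb D_{j-1}A_V)\longrightarrow\operatorname{map}_K(\bar A,\mathbb D_{j-1}A_V\wedge A)\xrightarrow{\ \beta_j\ }\operatorname{map}_K(\bar A,S^{-V}\wedge\mathbb D_jA_V).$$
The first map is $\gamma\mapsto(\gamma\wedge1)\circ\mathrm{diag}$.

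This first map is an equivalence. Indeed, $\Sigma^{\infty+2}\mathrm{diag}$ is the fibrewise diagonal
$$\sigma_K(Q\cup_{\partial Q}B)\to\sigma_KQ\wedge\sigma_KB.$$
Equivalence (2) is evaluation on the fundamental class $c$ of §3. So, with $E=\mathbb D_{j-1}A_V$, the first map becomes the cap product
$$\cap\,c:\Gamma(K,Q;E)\to\int_KS^{-\xi}\wedge\sigma_KB\wedge E.$$
This is Poincaré–Lefschetz duality for the triad $(K;Q,B)$.

The fibre of the composite is therefore
$$\operatorname{map}_K\Big(\bar A,\big(\mathbf C_j\wedge S^{V\otimes\bar\rho_j}\wedge A^{\wedge j}\big)_{h\Sigma_j}\Big).$$
By (2), (3) and (7), this is $\Sigma^{-2}L_j(\xi\oplus V)$. We have identified the layer of $\Omega^2\mathcal M$. Looping is invertible on homogeneous functors by (W3), so the proposition follows. ∎

## 6. Proofs of A–D

**Proof of Theorem A.** The functor $\mathcal M$ depends functorially on $\xi\in\mathcal B$. Let $\mathbf T_n^{(j)}$ be the space over $\mathcal B$ with fibres $T_{j-1}\mathcal M(0)$. By Proposition 3.1, this is a tower under $\mathbf T_n(K,Q)$. By Lemma 5.1, its first stage is $\mathcal B$. By Proposition 4.3, the connectivity of $\mathbf T_n(K,Q)\to\mathbf T_n^{(j)}$ tends to infinity with $j$.

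Put $m=j-1\ge1$, and let $x\in T_{m-1}\mathcal M(0)$. Since $0$ is initial in $\mathcal J$, we can form the functor
$$H(V)=\operatorname{fib}_x\big(T_m\mathcal M(V)\to T_{m-1}\mathcal M(V)\big).$$
It is polynomial of degree at most $m$. By Proposition 4.3, it satisfies the connectivity hypothesis of Lemma 2.1. So $H\simeq\operatorname{Null}(e:\mathbb S\to\Lambda)$ for an $m$-homogeneous $\Lambda$.

Choose $V_0$ as in Lemma 5.1, and so large that $T_{m-1}\mathcal M(V_0)$ is connected. This is possible by Proposition 4.3 and the contractibility of $T_0\mathcal M$. The image of $x$ is then joined to the basepoint $B$. Thus $H(V_0\oplus-)$ is the layer computed in Proposition 5.2, and (W3) gives
$$\Lambda(V_0\oplus V)\simeq\Sigma L_j(\xi\oplus V_0\oplus V),$$
naturally in $V$.

Under (W3), shifting by $V_0$ smashes the coefficient spectrum with the invertible $O(m)$-spectrum $S^{\mathbb R^m\otimes V_0}$. We may therefore cancel the shift:
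$$\Lambda(V)\simeq\Sigma L_j(\xi\oplus V)=\Sigma\big(S^{V\otimes\bar\rho_j}\wedge\widetilde L_j(\xi)\big)_{h\Sigma_j}.$$
Evaluating at $V=0$ proves (2), with $o_j(x)=e$. Evaluating on $0\to\mathbb R$ proves (3).

Since $L_j(\xi)$ is $\kappa_j$-connective, (2) shows that $\mathbf T_n^{(j)}\to\mathbf T_n^{(j-1)}$ is $\kappa_j$-connected. The numbers $\kappa_j$ increase with $j$. Together with convergence, this proves (1). ∎

**Proof of Corollary B.** Let $\mathbf F^{(j)}$ be the fibre of $\mathbf T_n^{(j)}\to\mathbf T_{n+1}^{(j)}$ over the image of $\alpha$. These spaces have limit $\mathbf F$. A fibre of $\mathbf F^{(j)}\to\mathbf F^{(j-1)}$ is a fibre of $H(0)\to H(\mathbb R)$, in the notation above. It is thus the space of nullhomotopies of a lift of $e$ to the fibre of $\Lambda(0)\to\Lambda(\mathbb R)$.

The cofibre sequence $S(\bar\rho_j)_+\to S^0\to S^{\bar\rho_j}$ identifies that fibre with the suspension of the stated spectrum. The stated spectrum is $\kappa_j$-connective, which gives the connectivity claim. ∎

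**Proof of Theorem C.** Let $K$ be the mapping cylinder of $f$. Take $Q=N\sqcup P$, $n=d+1$ and $k=p+1$. We show that $\mathrm{Emb}_f\simeq\mathbf T_n(K,Q)$.

By definition [GK1, K5], a Poincaré embedding over $f$ is a factorization $\partial N\sqcup\partial P\to B\to N$ such that $(B,\partial N\sqcup\partial P)$ is a Poincaré pair and the map
$$N'=P\cup_{\partial P}B\to N$$
is an equivalence.

For any factorization, $B\to N'$ is 2-connected, because $\partial P\to P$ is. So an embedding gives a Poincaré thickening with underlying pair $(N\times I,\partial(N\times I))$. Conversely, for a thickening, $N'\to K$ is an isomorphism on $\pi_0$ and $\pi_1$. Duality gives
$$H_*(K,N';\mathbb Z\pi)\cong H^{n-*}(K,N;\mathbb Z\pi)=0,$$
so $N'\to K$ is an equivalence. The two spaces therefore consist of the same factorizations.

In the smooth case, a block embedding $e$ with a homotopy to $f$ gives the thickening $N\times I\times\Delta^q$. Here $N$ lies in one end and $e(P)$ in the other.

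Conversely, let $W$ be a $q$-simplex of thickenings whose boundary has this form. The same duality argument, together with the simplicity of the marking, shows that $W$ is an $s$-cobordism on $N\times\Delta^q$. It is trivialized over $\partial(N\times\Delta^q)$, using a collar along $\partial N\times\Delta^q$. Since $d\ge5$, the $s$-cobordism theorem extends this trivialization. So $W$ also has the stated form, and the map from $\mathrm{Emb}_f$ is an equivalence.

Now apply Theorem A. A point of $\mathcal B$ is the bundle $\xi=TN\oplus\mathbb R$ together with a stable identification $TP\simeq f^*TN$. Also
$$\Gamma(K,Q;E)=\Sigma^{-1}\Gamma(P;f^*E).$$
Using this in all $j$ coordinates contributes a factor $S^{-\rho_j}$. The trivial summand of $\xi$ contributes $S^{\bar\rho_j}$. Their product is $S^{-1}$, which gives the stated layers. Finally, $\kappa_{j+1}=(j+1)(d-p-2)-d+3$. ∎

**Proof of Corollary D.** Take the Poincaré version with $K=*$, $Q=\emptyset$ and $n=3$. Then $\mathcal M(V)$ is the fibre of $BG(\mathbb R^3\oplus V)\to BG$. Its layer of degree $m$ is
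$$\Omega^\infty\big(\mathbb W_{m+1}\wedge S^{(\mathbb R^3\oplus V)\otimes\bar\rho_{m+1}}\big)_{h\Sigma_{m+1}}.$$
Cancel the shift by $\mathbb R^3$, as in the proof of Theorem A. ∎

## 7. Proof of Theorem E

**Lemma 7.1.** *On simply connected pointed spaces, the map $P_{j-1}J\to\Omega^{\infty-1}\mathbb D_j$ classifying $P_jJ$ is naturally null after rationalization.*

*Proof.* The James–Hopf invariant $JX\to\Omega^\infty\Sigma^\infty X^{\wedge j}$ factors through $P_jJ$, because its target is $j$-homogeneous. On $j$-th derivatives it gives a map $\mathbf{Lie}(j)\to\Sigma^\infty_+\Sigma_j$. The Hurewicz map takes Samelson products to commutators. So on $\pi_0$ this map is the inclusion of Lie words into associative words. By Maschke's theorem, it has a rational equivariant retraction.

We obtain a natural map $P_jJ\to\Omega^\infty(\mathbb D_j)_{\mathbb Q}$ which restricts to rationalization on the fibre $\Omega^\infty\mathbb D_j$. Hence
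$$(P_jJ)_{\mathbb Q}\simeq(P_{j-1}J)_{\mathbb Q}\times\Omega^\infty(\mathbb D_j)_{\mathbb Q}.$$
The rationalized principal fibration thus has a natural section. ∎

Take $Q=\emptyset$. Only finitely many classes in $[K,BO]$ have given rational Pontryagin classes, so we may fix $\xi$.

For $B\in\mathcal M(0)$, the family $A=B*S^0$ is pointed, has dimension at most $n+2$, and satisfies $\Sigma^\infty A\simeq Y$. The image of $B$ in $\mathcal M(\mathbb R^2)$ is $\Sigma A$.

Let $\mathcal P(V)$ be the space of pointed families $B'$ over $K$ with simply connected fibres, equipped with an equivalence $\Sigma^\infty B'\simeq S^V\wedge\Sigma Y$. Forgetting the base section gives a map $\mathcal P(0)\to\mathcal M(\mathbb R^2)$. It suffices to show that the points $\Sigma A$ lie in finitely many components of $\mathcal P(0)$.

Paths from $\Sigma A$ to $\Sigma A'$ in $\mathcal P(V)$ are lifts of the given map $A\to\Omega^\infty\Sigma^\infty A'$ to $\Omega^VJA'_V$. By (W1) and (W2), paths in $T_m\mathcal P(V)$ are lifts to $\Omega^VP_{m+1}J(A'_V)$. The dimension of $A$ is bounded. So for a sufficiently large $m$, independent of $A$ and $A'$, a path exists in $T_m\mathcal P(0)$ only if one exists in $\mathcal P(0)$.

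We now show by induction on $m$ that the points $\Sigma A$ lie in finitely many components of $T_m\mathcal P(0)$. For $m=0$ they lie in one component.

For the inductive step, fix a basepoint $\Sigma A$. Consider all points $\Sigma A'$ that can be joined to it in $T_{m-1}\mathcal P(0)$, and choose such a path $\gamma$ for each. Write the $m$-th layer of $\mathcal P$ as $\Omega^\infty\Lambda$. The pair $(\Sigma A',\gamma)$ defines a class $d\in\pi_0\Lambda(0)$, which determines the component of $\Sigma A'$ in $T_m\mathcal P(0)$.

As a functor of $V$, the space of lifts of $\gamma$ to a path in $T_m\mathcal P(V)$ between the two given points is $\operatorname{Null}(d)$. By the description of paths above, it is also $\operatorname{Null}(o)$. Here $o\in\pi_0\Lambda'(0)$ is the obstruction to lifting $\gamma$ through $P_{m+1}J\to P_mJ$, and
$$\Lambda'(V)=\Sigma\operatorname{map}_K\Big(Y,\big(\mathbf{Lie}(m+1)\wedge S^{V\otimes\bar\rho_{m+1}}\wedge Y^{\wedge(m+1)}\big)_{h\Sigma_{m+1}}\Big).$$

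Taking $A'=A$ and $\gamma$ constant shows, by (W3), that $\Lambda\simeq\Lambda'$. In particular, the coefficient spectrum of $\Lambda$ is bounded below. For each $(A',\gamma)$, Lemma 2.1 now gives $(\Lambda,d)\simeq(\Lambda',o)$. Since $Y$ is finite, Lemma 7.1 shows that $o$ is torsion. Hence so is $d$.

Because $\pi_1K$ is finite, $\Omega K$ has finitely generated homology in each degree. The fibres of $Y$ are therefore of finite type, and so is $\Lambda'(0)$. Thus $\pi_0\Lambda(0)$ has a finite torsion subgroup, and there are only finitely many possible classes $d$. This completes the induction.

**One factor of $I$ does not suffice.** Take $K=S^4\times S^4$, $n=12$ and $\xi$ trivial. Then $D=S^{-8}$, so $\mathcal M_\xi=\operatorname{Map}(K,G/G(4))$.

Let $u\in\pi_4(G/G(4))$ be the class of $TS^4$ with a stable trivialization. Its Euler number is $2$. The group $\pi_7(G/G(4))$ is finite, so the Whitehead product $[tu,tu]$ vanishes for infinitely many $t$. For these $t$, the map $tu\vee tu$ extends over $K$.

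Proposition 3.1 gives stably parallelizable thickenings $W_t$. The boundary of $W_t$ is, up to homotopy, an $S^3$-fibration over $K$ with Euler class $e=2t(x+y)$, where $x,y$ are the standard generators of $H^4(K)$. Therefore
$$H^*(\partial(W_t\times I))=H^*(K)[z]/(z^2-ez).$$
The discriminant $e^2=8t^2xy$ is unchanged by substitutions $z\mapsto\pm z+h$ with $h\in H^4(K)$. So $8t^2$ is a diffeomorphism invariant of $W_t\times I$, and infinitely many of these manifolds are distinct. ∎

## References

[A] M. Aouina, *The moduli space of thickenings*, arXiv preprint, February 2007.

[AK] M. Aouina and J. R. Klein, *On C. T. C. Wall's suspension theorem*, Forum Math. 18 (2006).

[AM] G. Arone and M. Mahowald, *The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres*, Invent. Math. 135 (1999).

[BO] D. Barnes and P. Oman, *Model categories for orthogonal calculus*, Algebr. Geom. Topol. 13 (2013).

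[C] G. Cooke, *Thickenings of CW complexes of the form $S^m\cup_\alpha e^n$*, Trans. Amer. Math. Soc. 247 (1979).

[CW] F. X. Connolly and B. Williams, *Embeddings up to homotopy type and geometric suspensions of manifolds*, Quart. J. Math. 29 (1978).

[G] T. G. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

[GK1] T. G. Goodwillie and J. R. Klein, *Multiple disjunction for spaces of Poincaré embeddings*, J. Topol. 1 (2008).

[GK2] T. G. Goodwillie and J. R. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015).

[GW] T. G. Goodwillie and M. Weiss, *Embeddings from the point of view of immersion theory II*, Geom. Topol. 3 (1999).

[H1] A. Haefliger, *Enlacements de sphères en codimension supérieure à 2*, Comment. Math. Helv. 41 (1966).

[H2] A. Haefliger, *Differentiable embeddings of $S^n$ in $S^{n+q}$ for $q>2$*, Ann. of Math. 83 (1966).

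[Hab] N. Habegger, *Embedding up to homotopy type: the first obstruction*, Topology Appl. 17 (1984).

[He] G. Heuts, *Goodwillie approximations to higher categories*, Mem. Amer. Math. Soc. 272 (2021).

[J] B. Johnson, *The derivatives of homotopy theory*, Trans. Amer. Math. Soc. 347 (1995).

[K1] J. R. Klein, *Poincaré duality embeddings and fiberwise homotopy theory*, Topology 38 (1999).

[K2] J. R. Klein, *The dualizing spectrum of a topological group*, Math. Ann. 319 (2001).

[K3] J. R. Klein, *Moduli of suspension spectra*, Trans. Amer. Math. Soc. 357 (2005).

[K4] J. R. Klein, *Embeddings, normal invariants and functor calculus*, arXiv:1408.6469.

[K5] J. R. Klein, *Embedding, compression, and the relative Hopf invariant*, arXiv:2602.19266.

[Ko] D. Kosanović, *Lie structures in homotopy and isotopy calculi*, arXiv:2505.01375.

[L] J. Lurie, *Higher Algebra*, 2017.

[M] B. Mazur, *Differential topology from the point of view of simple homotopy theory*, Publ. Math. IHÉS 15 (1963).

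[Qn] F. Quinn, *A geometric formulation of surgery*, in Topology of Manifolds, Markham, 1970.

[Wa1] C. T. C. Wall, *Classification problems in differential topology IV: Thickenings*, Topology 5 (1966).

[Wa2] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.

[Wa3] C. T. C. Wall, *Finiteness conditions for CW complexes II*, Proc. Roy. Soc. London A 295 (1966).

[We1] M. Weiss, *Orthogonal calculus*, Trans. Amer. Math. Soc. 347 (1995).

[We2] M. Weiss, *Erratum to "Orthogonal calculus"*, Trans. Amer. Math. Soc. 350 (1998).
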